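\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\F}{\mathbb F}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\wh}{\widehat}

\begin{document}
\title{Finiteness of $p$-adic cohomology with logarithmic decay}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a cohomology theory for $F$-crystals with logarithmic decay on smooth varieties of characteristic $p$, and prove finiteness theorems for it. Over a finite field, it accounts for the zeros and poles of the $L$-function in the whole disc where Wan proved meromorphy. As an application, we show that on any smooth affine variety the separated $i$-th cohomology of forms with $c$-log decay is the part of rigid cohomology of slopes at least $i-c$.
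\end{abstract}

\tableofcontents

\section{Introduction: logarithmic decay}

The power series with logarithmic decay of Dwork--Sperber \cite{DS} and Wan \cite{W96} lie between the convergent and the overconvergent ones. Our aim is to construct the cohomology theory belonging to these series, and to prove finiteness theorems and a trace formula for it. We begin with the definitions and the known results on $L$-functions.

Fix a perfect field $k$ of characteristic $p>0$. Put $W=W(k)$ and $K=W[1/p]$, with Frobenius $\sigma$ and $|p|=p^{-1}$. A \emph{variety} is a smooth separated $k$-scheme of finite type and pure dimension.

A \emph{frame} is a surjection $P\to R$ from a smooth $W$-algebra to a smooth $k$-algebra. The $p$-adic completion $D$ of its PD-envelope has no $p$-torsion, and we denote the frame also by $D$. Choose algebra generators $x_1,\dots,x_N$ of $P$ and generators $p,f_1,\dots,f_s$ of the kernel. Let $\Fil_m\subseteq D$ be the $W$-span of the products $x^u\gamma_v(f)$ with $|u|+|v|\le m$. For $a\in D$ and $n\ge1$, put
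\[ \deg_n a=\min\{m\ge1\mid a\in\Fil_m+p^nD\}. \]
For $0<r\le\infty$, let $\cG_r$ be the set of positive sequences $g$ with $g(n)=O(p^{n/c})$ for all $0<c<r$. Let $D_r$ be the ring of those $a\in D$ with $(\deg_na)_n\in\cG_r$. A \emph{morphism} of frames is a PD-homomorphism $D\to D'$ over $W$ which sends $P$ into $D'_\infty$. We shall see that morphisms preserve the rings $D_r$, and that these rings are independent of the generators.

A \emph{lift} of an affine variety is a frame of the form $A\to A/p$, for which we take $s=0$. Lifts exist by \cite{El}. In this case we write $A_r$ for $D_r$, so that $A^\dagger\subseteq A_r\subseteq\wh A$, where $A^\dagger$ is the weak completion. For example, $W[x]_r$ consists of the series $\sum a_mx^m\in W[[x]]$ with $|a_m|m^c\to0$ for all $c<r$.

A \emph{crystal with $r$-log decay} on a variety $X$ is a finite locally free crystal $\cM$ on $X/W$ with the following additional data. For each frame $D$ with a map $\Spec R\to X$, we are given a finite projective $D_r$-submodule $M_D\subseteq\cM(D)$, stable under the connection, with $M_D\otimes_{D_r}D=\cM(D)$. We require $M_D\otimes_{D_r}D'_r=M_{D'}$ for each morphism of frames over $X$. If $X$ is affine with lift $A$, this amounts to a finite projective $A_r$-module with a topologically quasi-nilpotent integrable connection (Proposition \ref{prop:conn}).

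An \emph{$F$-crystal with $r$-log decay} is such an object $\cN$ with a morphism $\Phi:\Fr^*\cN\to\cN$ of such objects. It is \emph{unit-root} if $\Phi$ is an isomorphism. On an affine variety, we call it \emph{overconvergent} if the module, the connection and $\Phi$ are defined over $A^\dagger$. The basic non-overconvergent examples, with $r=1$, are the unit-root parts of ordinary families studied in \cite{DS}. See also Kramer-Miller \cite{KM}, whose parameter is our $1/r$.

When $k=\F_q$ with $q=p^a$, one has the $L$-function
\[ L(\cN,T)=\prod_{x\in|X|}\det(1-T^{\deg x}\Phi^{a\deg x}\mid\cN_x)^{-1}. \]
The following two results are known.

\begin{thm}[Wan \cite{W96}]\label{thm:wan}
If the Frobenius matrix has $r$-log decay, then $L(\cN,T)$ is meromorphic on $|T|<q^r$.
\end{thm}

\begin{thm}[Emerton--Kisin \cite{EK}]\label{thm:ek}
Let $\cL$ be a lisse $\mathbb Z_p$-sheaf on $X/\F_q$. The quotient of its $L$-function by the alternating product of the characteristic polynomials of Frobenius on $H^i_{\mathrm c}(X_{\bar k},\cL)[1/p]$ has neither zeros nor poles on $|T|\le1$.
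\end{thm}

Thus the zeros and poles on the unit circle come from finite-dimensional cohomology groups. For overconvergent coefficients, rigid cohomology explains all of them. This leaves the problem of finding canonical finite-dimensional groups behind Theorem \ref{thm:wan}, and of relating cohomology with logarithmic decay to rigid cohomology. D'Addezio has announced a crystalline cohomology with growth conditions, called edged crystalline cohomology, which includes logarithmic decay. We know of no finiteness theorem for cohomology with logarithmic decay, and we do not compare our definition with his.

We define the cohomology as follows. For a frame $D$ over $X$, put $\Omega_D^\bullet(\cM)=M_D\otimes_P\Omega^\bullet_{P/W}$. For an affine open $U=\Spec R$ of $X$, each finite generating set $S\subseteq R$ gives a frame $W[x_s\mid s\in S]\to R$, denoted by $D_S$. Using all coordinates at once, as in \cite{BMS}, we get a presheaf of complexes
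\[ \cK(U)=\varinjlim_S\Omega^\bullet_{D_S}(\cM)[1/p]. \]
Let $H^i_{(r)}(X,\cM)$ be the Zariski hypercohomology of its sheafification. It is functorial in $X$ and $\cM$.

When $X$ is affine with lift $A$, there is also a Banach version. Choose integers $|\alpha|\ge1$ and elements $e_\alpha\in\Fil_{|\alpha|}$ such that, for each $m\geq1$, those with $|\alpha|\le m$ reduce to a basis of the image of $\Fil_m$ in $A/p$. They form an orthonormal basis of $\wh A[1/p]$. For $0\le c<r$, put
\[ A_{[c]}=\Bigl\{\sum a_\alpha e_\alpha\Bigm|a_\alpha\in K,\ |a_\alpha||\alpha|^c\to0\Bigr\},\qquad
\Bigl\|\sum a_\alpha e_\alpha\Bigr\|_c=\max|a_\alpha||\alpha|^c. \]
We shall see that $\Omega^\bullet_{[c]}=\Omega^\bullet_A(\cM)\otimes_{A_r}A_{[c]}$ is a complex of Banach spaces. Let $H^i_{[c]}(X,\cM)$ be its cohomology with the quotient topology. For $c=0$ this is rational crystalline cohomology. It is infinite-dimensional for every $c$, already on the affine line (Remark \ref{rem:sharp}).

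Now let $\cM$ be the dual of an $F$-crystal $\cN$, and let $\Psi:\cM\to\Fr^*\cM$ be the transpose of $\Phi$. The $\sigma$-linear maps $x_s\mapsto x_s^p$ induce a map $\varphi$ from the cohomology of $\cM$ to that of $\Fr^*\cM$. It is bijective by Proposition \ref{prop:cartier}, so we obtain a $\sigma^{-1}$-linear operator
\[ \theta=\varphi^{-1}\circ\Psi \]
on the cohomology of $\cM$. For $\cN=\cO$ it is the inverse of Frobenius. For a $K$-vector space $H$ with such an operator, let $H_{\le\mu}$ be the sum of the finite-dimensional stable subspaces on which $\theta$ is bijective with slopes $\le\mu$. Here $p\sigma^{-1}$ has slope $1$. We can now state our theorem.

\begin{thm}\label{thm:main}
Let $X$ be a variety of dimension $d$, let $\cN$ be an $F$-crystal with $r$-log decay on $X$ with dual $\cM$, and let $0\le c<r$.

\smallskip\noindent
$(1)$ Suppose that $X$ is affine. Then $H^i_{[c]}(X,\cM)$, with its topology and $\theta$, is functorial and independent of all choices. The natural map
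\[ H^i_{(r)}(X,\cM)_{\le c-i}\longrightarrow H^i_{[c]}(X,\cM)_{\le c-i} \]
is an isomorphism of finite-dimensional spaces. If $\cN$ is overconvergent, the part $H^i_{\mathrm{MW}}(X,\cM)_{\le c-i}$ of Monsky--Washnitzer cohomology maps isomorphically onto both.

\smallskip\noindent
$(2)$ Suppose that $X$ is affine and $\cN$ is unit-root. Then
\[ H^i_{[c]}(X,\cM)=H^i_{[c]}(X,\cM)_{\le c-i}\oplus\overline{\{0\}}. \]
In particular, the separated quotient is finite-dimensional. If $c\ge1$, then $\overline{\{0\}}$ is the kernel of the map to $H^i_{[c-1]}(X,\cM)$.

\smallskip\noindent
$(3)$ Suppose that $k=\F_q$, $q=p^a$. Then the spaces $H^i_{(r)}(X,\cM)_{\le c-d}$ are finite-dimensional, vanish for large $i$, and have Mayer--Vietoris sequences. The function
\[ L(\cN,T)\prod_i\det\bigl(1-q^dT\theta^a\mid H^i_{(r)}(X,\cM)_{\le c-d}\bigr)^{(-1)^i} \]
has neither zeros nor poles on $|T|\le q^c$.

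\smallskip\noindent
$(4)$ Suppose that $k$ is finite. Then $H^i_\rig(X/K)_{\le c-d}\cong H^i_{(r)}(X,\cO)_{\le c-d}$, compatibly with $\theta$.
\end{thm}

The proof uses the divided Frobenius $F=\varphi/p^i$ on the $i$-forms of a lift, which underlies the higher Cartier isomorphisms of Illusie--Raynaud \cite{IR}, and its left inverse $C$, which is a normalized Dwork operator. Modulo $p^n$, these operators multiply and divide pole orders by $p$, up to an error in $\cG_r$. We deduce that $F^j$ has norm $O(p^{cj})$, while $\|C^j\omega\|_c=o(p^{-cj})$ on a complement of a finite-dimensional space. In the unit-root case $F^jC^j$ is homotopic to the identity, so the closed forms in this complement are limits of exact forms. No good compactification is needed. The spectral argument extends that of Serre \cite{Se}, and our treatment of the boundary slope is modelled on the admissible distributions of Amice--V\'elu \cite{AV}.

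With constant coefficients, we find that rates of decay determine the slope filtration of rigid cohomology.

\begin{cor}
Let $X$ be an affine variety and $c\ge0$. Then $H^i_\rig(X/K)$ surjects onto the separated quotient of $H^i_{[c]}(X,\cO)$. The kernel is the part of Frobenius slopes $<i-c$.
\end{cor}

\begin{proof}
By \cite{Ber}, $H^i_\rig(X/K)$ is finite-dimensional and equals Monsky--Washnitzer cohomology. Frobenius slope $\lambda$ corresponds to $\theta$-slope $-\lambda$. Apply Theorem \ref{thm:main}(1), (2) with $r=\infty$.
\end{proof}

The closest earlier work on this point is that of Caro--D'Addezio \cite{CD}. It concerns the endpoint $c=0$, where they found slope obstructions to injectivity and proved separation results.

Section 2 contains the proof of Theorem \ref{thm:main}. The Appendix describes our coefficients in terms of connections.

\section{Proofs}

We first set up a way of tracking pole orders. The letters $e,B$ denote positive constants and $g$ denotes an element of $\cG_r$; they may be enlarged from line to line. Note that $\cG_r$ is stable under sums and under $g(n)\mapsto ng(n)$.

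Let $M$ be a finite projective $D_r$-module and put $\wh M=M\otimes_{D_r}D$. Write $M$ as a direct summand of a free module, and define $\deg_n$ on $\wh M$ as the maximum over the coordinates. Then $M$ consists of those $\omega\in\wh M$ with $(\deg_n\omega)_n\in\cG_r$. Let $T:\wh M\to\wh M'$ be a map between two such modules, possibly on different frames, which is semilinear for a power of $\sigma$. We call $T$ \emph{$\rho$-controlled} if there is $g\in\cG_r$ with
\[ \deg_nT\omega\le\rho\deg_n\omega+g(n)\qquad\text{for all }\omega,n, \]
and \emph{controlled} if this holds for some $\rho>0$. The numbers $\rho$ multiply under composition. Linear maps defined over $D_r$ are $1$-controlled. So are connections defined over $D_r$, because a derivation of $P$ sends $\Fil_m$ into $\Fil_{m+e}$.

\begin{lem}\label{lem:frames}
$(1)$ Morphisms of frames are controlled for every $r$. In particular, $D_r$ is functorial and independent of the generators.

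\noindent
$(2)$ Every frame $P\to R$ is a retract, over $\mathrm{id}_R$, of a frame $Q\to R$ with $Q$ a polynomial ring. Hence, for any two frames, every $k$-homomorphism $R\to R'$ lifts to a morphism.
\end{lem}

\begin{proof}
(1) Let $J$ be the kernel of $P\to R$, and let $P_m\subseteq P$ be the span of the monomials of degree $\le m$. The ideal $\bigoplus(J\cap P_m)$ of the noetherian ring $\bigoplus P_m$ is finitely generated. Therefore
\begin{equation}\label{eq:rees}
J\cap P_m\subseteq pP_{m+e}+\textstyle\sum_jf_jP_{m+e}.
\end{equation}
So $\gamma_l(\xi)\in\Fil_{l(m+e)}$ for any $\xi\in\Fil_m$ in the PD-ideal. Since $\gamma_l(\xi)\bmod p^n$ depends only on $\xi\bmod p^n$, every $\xi$ in the PD-ideal satisfies
\begin{equation}\label{eq:gamma}
\deg_n\gamma_l(\xi)\le l(\deg_n\xi+e)\qquad(l\ge1).
\end{equation}

Now let $\xi\in D_\infty$, and write $\xi=\xi_0+\xi_1$ with $\xi_0\in\Fil_e$ and $\xi_1\in p^2D$. We have $\gamma_j(\xi_1)\in p^jD$. Thus in the binomial expansion of $\xi^l$, only terms of degree $<n$ in $\xi_1$ survive modulo $p^n$. The same holds for $\gamma_l(\xi)$ if $\xi$ is in the PD-ideal. Hence these elements have $\deg_n\le el+g(n)$. Applying this in the target frame to the images of the $x_j$ and $f_j$ proves (1).

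(2) Write $P=Q/I$ with $Q$ a polynomial ring. By \cite[Tag 07M7]{St}, there are an \'etale $Q$-algebra $E$ with $E/IE=P$ and a $W$-algebra section $P\to E$. Let $(p,f_1,\dots,f_s)$ be the kernel of $Q\to R$, let $D'$ be this frame, and put $T=Q[f_j^p/p]\subseteq Q[1/p]$. The natural map $T\to D'$ extends to $T^\dagger\to D'_\infty$.

By \'etaleness, $E\to R$ lifts to a $Q$-algebra map $E\to Q/(p,f_j^p)$, which we compose with the map to $T/p$. The pair $(T^\dagger,p)$ is henselian \cite{Et}, so this lifts to $E\to T^\dagger$. The composite $P\to E\to D'$ defines a morphism $D\to D'$.

The $Q$-algebra maps $E\to D'\to D$ and $E\to P\to D$ agree modulo the PD-ideal, which is a nil ideal modulo each $p^n$. They are therefore equal, and $D\to D'\to D$ is the identity. The last assertion is clear for a polynomial source, and follows in general.
\end{proof}

By (1), morphisms of frames over $X$ induce controlled maps on the complexes $\wh\Omega^\bullet_D(\cM)$. This and the next result apply also to $\sigma$-linear morphisms, by twisting the $W$-algebra structure.

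\begin{prop}\label{prop:homotopy}
Let $u,u':D\to D'$ be morphisms of frames over $X$ inducing the same map $R\to R'$. Then the induced maps of de Rham complexes differ by a controlled homotopy. In particular, a morphism over $\mathrm{id}_R$ induces a controlled homotopy equivalence.
\end{prop}

\begin{proof}
By Lemma \ref{lem:frames}(2) we may assume $P=W[x_1,\dots,x_N]$. Changing one variable at a time, we may assume that $u,u'$ differ only on $x_1$. Put $\xi=u'(x_1)-u(x_1)$.

Let $D''$ be the frame $P'[t]\to R'$ with $t\mapsto0$. Define $w:D\to D''$ by $w(x_1)=u(x_1)+t$ and $w(x_j)=u(x_j)$ for $j>1$. The evaluations $v_0,v_\xi:D''\to D'$ at $t=0,\xi$ are morphisms, and $v_0w=u$, $v_\xi w=u'$.

For $\eta\in\wh\Omega^\bullet_{D'}(\cM)$, put
\[ h(\gamma_l(t)\,dt\wedge\eta)=\gamma_{l+1}(t)\eta,\qquad h(\gamma_l(t)\eta)=0. \]
This defines a controlled operator on $\wh\Omega^\bullet_{D''}(\cM)$ with $\nabla h+h\nabla=1-v_0$. So $v_\xi hw$ is the required homotopy.
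\end{proof}

\begin{prop}\label{prop:affine}
If $X$ is affine with lift $A$, then $\Omega^\bullet_A(\cM)[1/p]$ computes $H^*_{(r)}(X,\cM)$.
\end{prop}

\begin{proof}
We may assume $X$ connected. For a principal open $U$ of $X$ defined by $h\in A$, put $\cL(U)=\Omega^\bullet_{A_h}(\cM)[1/p]$. Define $\cK'(U)$ like $\cK(U)$, using the frames $A_h[x_s\mid s\in S]\to\cO(U)$. Neither depends on $h$, since any other choice is invertible in $A_h^\dagger$. By Proposition \ref{prop:homotopy}, the maps $\cK\to\cK'\leftarrow\cL$ are quasi-isomorphisms of presheaves on principal opens.

By Cartan's criterion and the projectivity of $\Omega^i_A(\cM)$, it remains to prove that the augmented \v Cech complex
\[ 0\to A_r\to\textstyle\prod_j(A_{h_j})_r\to\prod_{j,j'}(A_{h_jh_{j'}})_r\to\cdots \]
is exact for a finite covering by nonempty principal opens. After inverting an element congruent to $1$ modulo $p$, we may assume that the $h_j$ generate the unit ideal. They are nonzerodivisors modulo $p^n$.

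Consider a cocycle modulo $p^n$ with components in $\Fil_m$. Write its components as $a_I/h_I^m$, where $h_I=\prod_{j\in I}h_j$ and $a_I\in A$ has degree $O(m)$. Raising a partition of unity to a power, we find $b_j\in A$ of degree $O(m)$ with $\sum b_jh_j^m=1$. Then $(\sum_jb_ja_{jI}/h_I^m)_I$ is a primitive modulo $p^n$ of degree $O(m)$. The constants are independent of $n$.

Now let $z$ be a cocycle of the displayed complex, and write $\delta$ for the differential. Choose primitives $y_n$ modulo $p^n$ of degree $O(\deg_nz)$. Then $y_{n+1}-y_n\equiv\delta w_n\bmod p^n$ with $w_n$ of degree $O(\deg_{n+1}z)$. The sequence $y_n-\delta(w_1+\dots+w_{n-1})$ converges to a primitive $y$ of $z$ with $\deg_ny=O(\deg_nz)$.
\end{proof}

Next we study Frobenius. Until the proof of Theorem \ref{thm:main}(3), let $X$ be affine with lift $A$, and fix a $\sigma$-linear lifting $\varphi:A^\dagger\to A^\dagger$ of Frobenius.

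\begin{lem}\label{lem:frob}
For $a\in\wh A$ and $n\ge1$, we have $\deg_n\varphi(a)\le p\deg_na+en$. Moreover, one can write
\[ a\equiv\sum_{0\le u_j<p}\varphi(a_u)x^u\pmod{p^n}\quad\text{with}\quad\deg_na_u\le p^{-1}\deg_na+en. \]
\end{lem}

\begin{proof}
Let $\Lambda(m)$ be the set of sums $\sum_{j\ge0}p^ja_j$ with $a_j\in\Fil_{m+ej}$. Take $e$ so large that $\varphi(x_j)-x_j^p\in p\Lambda(e)$ for all $j$. We have
\[ \Lambda(m)\Lambda(m')\subseteq\Lambda(m+m'),\qquad\Lambda(m)=\Fil_m+p\Lambda(m+e). \]
Hence $\varphi(x^v)-x^{pv}\in p\Lambda(p|v|+e)$, which gives the first assertion. Writing each monomial as $x^{pv+u}$, we also get
\[ \Lambda(m)\subseteq\textstyle\sum_u\varphi(\Fil_{m/p})x^u+p\Lambda(m+e). \]
Iterating this $n$ times gives the second assertion.
\end{proof}

Let $T:\wh M\to\wh M'$ be additive, and suppose that $T(x^u\mu)\in M'$ for $u$ as above and $\mu$ in a finite generating set of $M$. The lemma shows that
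\begin{equation}\label{eq:types}
T\text{ is }\begin{cases}
p\text{-controlled}&\text{if }T(a\omega)=\varphi(a)T\omega,\\
p^{-1}\text{-controlled}&\text{if }T(\varphi(a)\omega)=aT\omega,\\
1\text{-controlled}&\text{if }T(\varphi(a)\omega)=\varphi(a)T\omega.
\end{cases}
\end{equation}
If all the data are defined over $A^\dagger$, we can take $g(n)=en$.

\begin{prop}\label{prop:cartier}
There are a $p$-controlled map $F_0:\wh\Omega^i_A(\cM)\to\wh\Omega^i_A(\Fr^*\cM)$, a $p^{-1}$-controlled map $C_0$ in the opposite direction, and a $1$-controlled operator $h$ of degree $-1$ on $\wh\Omega^\bullet_A(\Fr^*\cM)$, such that $\varphi=p^iF_0$ and
\[ \nabla F_0=pF_0\nabla,\qquad C_0\nabla=p\nabla C_0,\qquad C_0F_0=1,\qquad1-F_0C_0=\nabla h+h\nabla. \]
\end{prop}

\begin{proof}
On $\Omega^i_{A^\dagger}$, put $F_0=\varphi/p^i$. The map $\varphi$ is finite locally free of degree $p^d$. It has a trace $\psi:\Omega^\bullet_{A^\dagger}\to\Omega^\bullet_{A^\dagger}$, which commutes with the differential and satisfies $\psi(1)=p^d$ and $\psi(\varphi\eta\wedge\omega)=\eta\wedge\psi\omega$; see \cite[\S8]{MW}, \cite[\S3]{vdP}. Taking $\eta$ of complementary degree, we see that $\psi$ is divisible by $p^{d-i}$ on $i$-forms. Put $C_0=\psi/p^{d-i}$. Then the first three displayed relations hold for trivial coefficients, and
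\[ C_0(F_0\eta\wedge\omega)=\eta\wedge C_0\omega. \]

Put $M=M_A$. We have $\wh\Omega^\bullet_A(\Fr^*\cM)=\wh M\otimes_{A^\dagger}\varphi_*\Omega^\bullet_{A^\dagger}$. If $\nabla m=\sum m_j\otimes\eta_j$, the differential of this complex is
\[ \nabla(m\otimes\omega)=m\otimes d\omega+p\textstyle\sum_jm_j\otimes F_0\eta_j\wedge\omega. \]
So the first three relations hold for $1\otimes F_0$ and $1\otimes C_0$. These maps are controlled as stated by \eqref{eq:types}.

The complex $\varphi_*\Omega^\bullet_{A^\dagger}$ is the direct sum of the image of $F_0$ and $G=\ker C_0$. By the Cartier isomorphism, $G/p$ is acyclic. It is a bounded complex of projective $A/p$-modules, so it has a linear contraction. Lift this contraction to an $A^\dagger$-linear operator on $G$, and let $h_1$ be the induced operator on $\wh M\otimes G$. It is $1$-controlled by \eqref{eq:types}.

The operator $\epsilon=1-\nabla h_1-h_1\nabla$ on $\wh M\otimes G$ is $1$-controlled, commutes with $\nabla$, and vanishes modulo $p$. So $\sum_j\epsilon^j$ is $1$-controlled, with error $ng(n)$. We take $h=h_1(\sum_j\epsilon^j)(1-F_0C_0)$.
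\end{proof}

Thus $\varphi$ is a homotopy equivalence after inverting $p$. By Proposition \ref{prop:affine} and a finite affine covering, it is bijective on $H^*_{(r)}$ for every variety. We put $C=C_0\Psi$. It is $p^{-1}$-controlled, and $\theta$ is induced by the chain map which equals $p^{-i}C$ in degree $i$.

We now turn the degree estimates into norm estimates. We extend an operator on a projective module by zero on a complement, and so regard it as an operator on a free module $\wh A^{\,l}$. The resulting basis is again denoted by $e_\alpha$. Only finitely many $\alpha$ have a given value of $|\alpha|$.

\begin{lem}\label{lem:matrix}
Let $T$ be $\rho$-controlled with error $g$, and write $Te_\alpha=\sum t_{\beta\alpha}e_\beta$. After adding $en$ to $g(n)$, we have
\begin{equation}\label{eq:support}
t_{\beta\alpha}\notin p^nW\ \Longrightarrow\ |\beta|\le\rho|\alpha|+g(n).
\end{equation}
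For $0\le c<r$ and $\kappa>1$, there is a sequence $\varepsilon(m)\to0$, depending only on $g,c,\kappa$, with
\begin{equation}\label{eq:matrix}
|t_{\beta\alpha}||\beta|^c\le\max\{(\kappa\rho|\alpha|)^c,\ \varepsilon(|\beta|)\}.
\end{equation}
Moreover, $T$ induces a bounded map of the corresponding Banach spaces with norm $\|\cdot\|_c$.
\end{lem}

\begin{proof}
By \eqref{eq:rees}, $\Fil_m\subseteq\sum_{|\beta|\le m}We_\beta+p\Fil_{m+e}$. Iterating this gives \eqref{eq:support}.

If $|\beta|\le\kappa\rho|\alpha|$, then \eqref{eq:matrix} is clear. Otherwise suppose $|t_{\beta\alpha}|=p^{1-n}$. Then $|\beta|\le\kappa'g(n)$, where $\kappa'=\kappa/(\kappa-1)$. So $|t_{\beta\alpha}||\beta|^c\le\varepsilon(|\beta|)$ for
\[ \varepsilon(m)=\sup\{p^{1-n}(\kappa'g(n))^c\mid\kappa'g(n)\ge m\}, \]
with $\sup\emptyset=0$. This tends to zero because $c<r$. It follows that each $Te_\alpha$ lies in the Banach space, with norm $O(|\alpha|^c)$.
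\end{proof}

In particular, the complexes $\Omega^\bullet_{[c]}$ are well defined. The maps and homotopies between lifts in Propositions \ref{prop:homotopy} and \ref{prop:cartier} act continuously on them.

We shall use the slope decomposition of a finite-dimensional space with a bijective $\sigma^{-1}$-linear operator $C$. If its slopes lie in $[\mu,\nu]$, then $\|C^j\|=O(p^{-\mu j})$ and $\|C^{-j}\|=O(p^{\nu j})$.

Let $E$ be a Banach space with a bounded $\sigma^{-1}$-linear operator $C$. We say that $E$ \emph{splits at $c$} if it is a direct sum $E'\oplus E''$ of closed stable subspaces such that:
\begin{itemize}
\item $E'$ is finite-dimensional, and $C$ is bijective on it with slopes $\le c$;
\item $p^{cj}\|C^jx\|\to0$ for every $x\in E''$.
\end{itemize}
No nonzero element of $E'$ satisfies the second condition, so this condition characterizes $E''$. Moreover, for any finite-dimensional $S$ with a bijective operator $C$ of slopes $\le c$,
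\begin{equation}\label{eq:negligible}
f\longmapsto f-CfC^{-1}\quad\text{is bijective on }\Hom_K(S,E''),
\end{equation}
with inverse $f\mapsto\sum_{j\ge0}C^jfC^{-j}$. So $E'$ contains every stable subspace of this kind. Hence the splitting is unique and is respected by continuous equivariant maps. A space which splits at $c$ also splits at every smaller number.

\begin{lem}\label{lem:riesz}
Suppose that for some $b>c$ the distance from $C^j$ to the operators of finite rank is $O(p^{-bj})$. Then $E$ splits at $c$, and $\|C^j|_{E''}\|=O(p^{-\lambda j})$ for some $\lambda>c$.
\end{lem}

\begin{proof}
Pass to an equivalent norm with values in $|K|$, and let $L$ be the unit ball. Choose a rational number $\nu=s/t\in(c,b)$, with $t$ so large that $T=p^{-s}C^t$ satisfies $TL\subseteq pL+N$ for a finitely generated $W$-module $N$. Let $l$ be the rank of $N$, and suppose $N\subseteq p^{-e}L$.

Let $V$ be the space of those $x_0\in E$ for which there is a bounded sequence $(x_j)_{j\ge0}$ with $Tx_{j+1}=x_j$. It is $C$-stable, and $TV=V$. We first show that it is finite-dimensional.

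Suppose that $T$ is injective on a subspace $S$ of dimension $m$. Consider the elementary divisors $p^{a_i}$ of $T(L\cap S)$ relative to $L\cap TS$. All $a_i$ are at least $-e$. At most $l$ of them are $\le0$, because the image of $N\cap L$ in $L/pL$ has dimension at most $l$. So $T$ multiplies the norms of $m$-fold exterior products by at most $p^{el-(m-l)}$. If $m>l(e+1)$, this factor is less than $1$. Applying this to $m$ bounded sequences as above, we see that any $m$ elements of $V$ are dependent.

Thus $V$ is finite-dimensional, $T$ is bijective on it, and $T^{-1}$ has bounded powers there. So $V$ is the largest finite-dimensional stable subspace with $C$-slopes $\le\nu$. It follows that the corresponding subspace of $E/V$ is zero.

Next we show that $\|T^j\|\to0$ on $E/V$. For this we may assume $V=0$. Consider the chains $(x_0,\dots,x_n)\in L^{n+1}$ with $Tx_{j+1}=x_j$. Suppose that for every $n$ there is one with $x_0\notin pL$. Let $\Lambda_{n,m}$ be the image of the module of chains under the map to $(L/p^mL)^m$ given by $(x_0,\dots,x_{m-1})$.

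Since $T^mL$ lies in the sum of $p^mL$ and a finitely generated module, $\Lambda_{n,m}$ has finite length for $n\ge2m$. These modules decrease with $n$, so they stabilize to a module $\Lambda_m$. The maps $\Lambda_{m+1}\to\Lambda_m$ are surjective, and $\Lambda_1\ne0$. The inverse limit therefore gives a nonzero element of $V$, a contradiction. Hence for some $n$ we have
\[ \|T^nx\|\le p^{-1}\max_{0\le j<n}\|T^jx\|\qquad\text{for all }x, \]
and the claim follows.

Finally, choose a continuous projection $\pi:E\to V$. The operator $\pi C-C\pi$ factors through $E/V$. So the differences $C^{-j-1}(\pi C-C\pi)C^j$ of the sequence $C^{-j}\pi C^j$ tend to zero. Its limit is a projection onto $V$ commuting with $C$. Take for $E'$ the part of $V$ of slopes $\le c$, and for $E''$ the sum of the remaining part and the kernel of this projection.
\end{proof}

If $\cN$ is overconvergent, define $\Omega^i_{\{\varrho\}}$ like $\Omega^i_{[c]}$, using the weights $\varrho^{|\alpha|}$ for $\varrho>1$ close to $1$. The union of these spaces is the Monsky--Washnitzer complex.

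\begin{prop}\label{prop:split}
For $c\le b<r$, the space $\Omega^i_{[b]}$ with the operator $C$ splits at $c$. In the overconvergent case, so does $\Omega^i_{\{\varrho\}}$. The finite-dimensional summand is the same in all these spaces.
\end{prop}

\begin{proof}
We work on the ambient free module, and write $E_b$ for its Banach space with norm $\|\cdot\|_b$. The operator $C^j$ is $p^{-j}$-controlled with error $2g$, independently of $j$.

First let $b>c$. By \eqref{eq:matrix} with $\kappa=2$, deleting finitely many rows of $C^j$ leaves an operator of norm at most $(2p^{-j})^b$. So Lemma \ref{lem:riesz} applies. Let $\Pi$ be the projection of $E_b$ onto $E'_b$, and let $\lambda>c$ be as in that lemma.

We extend $\Pi$ to $E_c$. Given $\alpha$, put $m=\lceil\log_p|\alpha|\rceil$. By \eqref{eq:matrix},
\[ \|C^me_\alpha\|_b\le B,\qquad\|C^je_\alpha\|_c\le B(p^{-j}|\alpha|)^c\quad(j\le m). \]
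Since $\Pi e_\alpha=C^{-m}\Pi C^me_\alpha$, we get $\|\Pi e_\alpha\|_b\le B|\alpha|^c$. So $\Pi$ extends continuously to $E_c$. We also obtain
\[ p^{cj}\|C^j(1-\Pi)e_\alpha\|_c\le
\begin{cases}B|\alpha|^c&(j\le m),\\ B|\alpha|^cp^{-(\lambda-c)(j-m)}&(j\ge m).\end{cases} \]
For $x=\sum a_\alpha e_\alpha\in E_c$ we have $|a_\alpha||\alpha|^c\to0$, and hence $p^{cj}\|C^j(1-\Pi)x\|_c\to0$. Thus $E_c$ splits at $c$, with $E'_c=E'_b$.

In the overconvergent case, take $g(n)=en$ and $\varrho^{pe}<p$. By \eqref{eq:support}, the connection and the idempotents defining our modules are bounded for the weights $\varrho^{|\alpha|}$. The entries of $C$ satisfy
\[ |t_{\beta\alpha}|\varrho^{|\beta|-|\alpha|}\le p\,\varrho^{-(p-1)|\beta|}. \]
So $C$ is a limit of operators of finite rank, and Lemma \ref{lem:riesz} applies. The inclusion into $E_c$ respects the splittings and has dense image. It therefore identifies the finite-dimensional summands.
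\end{proof}

We can now prove the assertions about affine varieties.

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Independence of choices and functoriality follow from Lemmas \ref{lem:frames}, \ref{lem:matrix} and Propositions \ref{prop:homotopy}, \ref{prop:cartier}.

Let $E^\bullet$ be one of the Banach complexes of Proposition \ref{prop:split}, and let $Z\subseteq E^i$ be the space of closed forms. We claim that $Z$ splits at $c$. Write $z\in Z$ as $z'+z''$ in $E^i$. Since $C\nabla=p\nabla C$, the form $\nabla z'$ lies in a finite-dimensional stable space of slopes $\le c+1$. On the other hand, $p^{(c+1)j}\|C^j\nabla z''\|\to0$. As $\nabla z'=-\nabla z''$, both vanish. This proves the claim.

The chain map $p^i\theta$ equals $p^{i-j}C$ in degree $j$. So each term of $\tau_{\le i}E^\bullet$ splits at $c$ for this operator, and the differential respects the splittings. Thus $\tau_{\le i}E^\bullet$ is the direct sum of a finite-dimensional complex $V^\bullet$ and a complex whose terms satisfy \eqref{eq:negligible}. By Proposition \ref{prop:split}, $V^\bullet$ does not depend on $E^\bullet$.

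Property \eqref{eq:negligible} passes to intersections, increasing unions and cohomology. Hence we have the same decomposition for $\Omega^\bullet_A(\cM)[1/p]=\bigcap_{b<r}\Omega^\bullet_{[b]}$, and for the Monsky--Washnitzer complex. In every case, the part of the $i$-th cohomology with $\theta$-slopes $\le c-i$ is $H^i(V^\bullet)$. We conclude by Proposition \ref{prop:affine}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Put $F=\Psi^{-1}F_0$, and replace $h$ by $\Psi^{-1}h\Psi$. Then $1-FC=\nabla h+h\nabla$. Since $F$ is $p$-controlled,
\[ \deg_nF^j\omega\le p^j(\deg_n\omega+g(n)). \]
By \eqref{eq:support} and the boundedness of $p^{-n}g(n)^b$, this gives $\|F^j\|_b=O(p^{bj})$ for $0\le b<r$.

Let $Z=Z'\oplus Z''$ be the splitting of the closed forms in $\Omega^i_{[c]}$. For $z\in Z$ we have
\begin{equation}\label{eq:telescope}
z-F^mC^mz=\nabla\sum_{j<m}p^{-j}F^jhC^jz.
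\end{equation}
If $z\in Z''$, then $\|F^mC^mz\|_c\le Bp^{cm}\|C^mz\|_c\to0$. So $Z''$ lies in the closure of the exact forms. The projection onto $Z'$ is continuous and preserves exact forms, and every subspace of $Z'$ is closed. Hence the image of $Z''$ in cohomology is exactly $\overline{\{0\}}$. This gives the direct sum decomposition.

Now let $c\ge1$. For $z\in Z''$,
\[ \|p^{-j}F^jhC^jz\|_{c-1}\le Bp^{cj}\|C^jz\|_c\to0. \]
So $z$ is exact in $\Omega^\bullet_{[c-1]}$ by \eqref{eq:telescope}.

Conversely, suppose that $z\in Z'$ equals $\nabla\eta$ with $\eta\in\Omega^{i-1}_{[c-1]}$. Write $\eta=\eta'+\eta''$ according to the splitting at $c-1$. By Proposition \ref{prop:split}, $\eta'\in\Omega^{i-1}_{[c]}$. The form $\nabla\eta''=z-\nabla\eta'$ lies in $Z'$ and satisfies $p^{cj}\|C^j\nabla\eta''\|_{c-1}\to0$. So it vanishes, and $z$ is already exact in $\Omega^\bullet_{[c]}$.
\end{proof}

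\begin{rem}\label{rem:sharp}
The loss of $1$ in (2) cannot be reduced. On the affine line, take $\mu>c$ and consider the forms
\[ \omega_l=\sum_{j\ge0}p^{\lceil\mu j\rceil}x^{lp^j}\frac{dx}x\in\Omega^1_{[c]}\qquad(l\ge1,\ p\nmid l). \]
They involve disjoint sets of monomials, and the primitive of $\omega_l$ lies in $A_{[c']}$ exactly when $\mu>c'+1$. So the image of $H^1_{[c]}\to H^1_{[c']}$ is infinite-dimensional whenever $c'\ge0$ and $c-1<c'\le c$.
\end{rem}

From now on let $k=\F_q$, and put $\Theta=q^d\theta^a$. On $i$-forms it equals $q^{d-i}C^a$, so it is linear and $q^{-1}$-controlled.

\begin{prop}\label{prop:trace}
If $X$ is affine, the function in Theorem \ref{thm:main}$(3)$ has neither zeros nor poles on $|T|\le q^c$.
\end{prop}

\begin{proof}
Let $(t_{\beta\alpha})$ be the matrix of $\Theta$ on $i$-forms. Suppose that a product of entries along a cycle is nonzero modulo $p^n$. Applying \eqref{eq:support} to the largest index in the cycle, we see that all its indices satisfy $|\alpha|\le2g(n)$. So the principal minors define a series $\Delta_i(T)=\det(1-T\Theta)\in W[[T]]$, and the diagonal entries define $\Tr_i(\Theta^m)$. Modulo $p^n$, both are computed on one finite block. In particular,
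\[ -T\Delta'_i/\Delta_i=\textstyle\sum_{m\ge1}\Tr_i(\Theta^m)T^m. \]

By \eqref{eq:matrix}, a principal minor of size $l$ has absolute value at most $B(\kappa/q)^{bl}$, for any $b<r$ and $\kappa>1$. So $\Delta_i$ is holomorphic on $|T|<q^r$.

We use the trace formula of Monsky \cite{Mo}, in the form of \cite[\S3]{W00}. For a finite free $A^\dagger$-module $N$ with any $\varphi$-linear map $\Phi$, it states that
\[ \sum_i(-1)^i\Tr_i(\Theta^m)=\sum_{x\in X(\F_{q^m})}\Tr(\Phi^{am}\mid N_{\tilde x}). \]
Here $\tilde x$ is the Teichm\"uller lift, $\Theta$ acts on $N^\vee\otimes\Omega^i$, and no connection is required. Both sides modulo $p^n$ depend only on the matrix of $\Phi$ modulo $p^n$. We make our module free by adding a complement with $\Phi=0$, and approximate its matrix by matrices over $A$. This proves the formula for $\cN$. Hence $L(\cN,T)=\prod_i\Delta_i(T)^{(-1)^{i+1}}$.

Fix $b\in(c,r)$, and split the complex $\Omega^\bullet_{[b]}$ at $c$ for the operator $p^d\theta$. Let $\Pi$ be the projection onto the finite-dimensional subcomplex $V^\bullet$, and put $Q_i(T)=\det(1-T\Theta\mid V^i)$. Up to sign, the coefficients of the logarithmic derivative of $\Delta_i/Q_i$ are the numbers $\Tr_i(\Theta^m(1-\Pi))$.

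Diagonal entries are bounded by the operator norm. So by Lemma \ref{lem:riesz} these numbers are $O(q^{-\lambda m})$ for some $\lambda>c$. The logarithmic derivative of the meromorphic function $\Delta_i/Q_i$ is therefore holomorphic on $|T|\le q^c$, and $\Delta_i/Q_i$ has neither zeros nor poles there. Finally, the alternating product of the $Q_i$ is unchanged when $V^\bullet$ is replaced by its cohomology, which is $H^*_{(r)}(X,\cM)_{\le c-d}$.
\end{proof}

It remains to pass to arbitrary varieties.

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
Let $\Sigma$ be the multiplicative set of monic polynomials over $K$ whose roots have absolute value $\ge q^{-c}$. Call a $K[\Theta]$-module $H$ \emph{admissible} if $H\to\Sigma^{-1}H$ is surjective with finite-dimensional kernel. The kernel is then killed by a single element of $\Sigma$. So $H$ is canonically the direct sum of this kernel and a module on which $\Sigma$ acts bijectively.

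It follows that admissible modules are stable under kernels, cokernels and extensions, and that taking the $\Sigma$-torsion is exact on them. For our cohomology groups, the $\Sigma$-torsion is $H_{\le c-d}$.

For affine $X$, the modules $H^i_{(r)}(X,\cM)$ are admissible. Indeed, for $Q\in\Sigma$ the $j$-th Taylor coefficient of $1/Q$ has absolute value $O(q^{cj})$. So this series inverts $Q(\Theta)$ on the complement of $V^\bullet$ in each $\Omega^\bullet_{[b]}$, and hence on the intersection of these complements.

In general, take a finite affine covering of $X$. The intersections $U_I$ are affine, and we have a $\theta$-equivariant spectral sequence
\[ E_1^{l,j}=\bigoplus_{|I|=l+1}H^j_{(r)}(U_I,\cM)\Longrightarrow H^{l+j}_{(r)}(X,\cM). \]
Thus the abutment is admissible and vanishes in large degrees. This spectral sequence and the Mayer--Vietoris sequences remain valid after taking the parts of slopes $\le c-d$. The assertion about $L(\cN,T)$ now follows from Proposition \ref{prop:trace} by inclusion and exclusion.
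\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(4)]
Embed each member of a finite affine covering in an affine space. The product embeddings give polynomial frames $P_I\to\cO(U_I)$, with kernels $J_I$ and completed PD-envelopes $D_I$. Rigid cohomology is computed by the total complex of the rigid complexes of the $U_I$ for these embeddings; see \cite[\S4]{Bes}, \cite{CT}.

Put $T_I=P_I[f^p/p\mid f\in J_I]$. Then $T_I^\dagger[1/p]$ is the ring of overconvergent functions on the closed tube of radius $|p|^{1/p}$ around $U_I$, which is affinoid. Restrict to these tubes, and then apply the maps $T_I^\dagger\to(D_I)_\infty$ from the proof of Lemma \ref{lem:frames}. These operations are compatible with the maps between the $U_I$ and with the $p$-th power map on coordinates. We obtain Frobenius-equivariant maps $H^i_\rig(X/K)\to H^i_{(r)}(X,\cO)$, and a map of the spectral sequences of the covering.

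For a lift $A$ of $U_I$, choose a map $P_I\to A$ over $\cO(U_I)$. The induced map from rigid cohomology to the cohomology of $\Omega^\bullet_{A^\dagger}[1/p]$ is the comparison isomorphism of \cite[\S1]{Ber}. So by (1), the map on $E_1$-terms is an isomorphism on the parts of slopes $\le c-d$. All terms are admissible, since rigid cohomology is finite-dimensional. The assertion follows.
\end{proof}

\appendix
\section{Crystals and connections}

Here we check that, on an affine variety, a crystal with $r$-log decay can be given on a single lift.

\begin{prop}\label{prop:conn}
Let $X$ be affine with lift $A$. The functor $\cM\mapsto M_A$ is an equivalence from crystals with $r$-log decay to finite projective $A_r$-modules $M$ with an integrable connection which is topologically quasi-nilpotent on $\wh M$.
\end{prop}

\begin{proof}
Such an $M$ defines a finite locally free crystal $\cM$ with $\cM(\wh A)=\wh M$, by \cite[\S6]{BO}. Given a frame $D$ over $X$, use Lemma \ref{lem:frames}(2) to choose a morphism $u:\wh A\to D$ over $X$. Put
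\[ M_D=M\otimes_{A_r,u}D_r\subseteq\cM(D). \]
It is enough to show that another choice $u'$ gives the same submodule.

As in the proof of Lemma \ref{lem:frames}(2), there are maps $A\to E\xrightarrow{\pi}A$ with composite the identity, where $E$ is \'etale over $W[x_1,\dots,x_N]$. Put $M_E=M\otimes_{A_r}E_r$, and let $\nabla_j$ be its covariant derivatives in the coordinates $x_j$. The operators $\nabla_j^p$ are linear and nilpotent on $\wh M_E/p$. So $\nabla^v\equiv0\bmod p^n$ for $|v|\ge en$.

Put $\xi_j=u\pi(x_j)-u'\pi(x_j)$. These elements lie in $D_\infty$ and in the PD-ideal. For $m\in M$, Taylor's formula in $\cM(D)$ reads
\[ u^*m=\sum_v\gamma_v(\xi)\,(u'\pi)^*(\nabla^vm). \]
Only terms with $|v|<en$ matter modulo $p^n$. For these terms, both $\nabla^vm$ and $\gamma_v(\xi)$ have $\deg_n\le ng(n)$: the first because the $\nabla_j$ are $1$-controlled, the second by \eqref{eq:gamma}. Since $u'\pi$ is controlled, $u^*m$ belongs to $M\otimes_{A_r,u'}D_r$. By symmetry, the two submodules agree.
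\end{proof}

\end{document}
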